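\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][]{\noindent{\bf Proof #1: }}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\LF}{(\mathcal{LF})}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\pg}{\mathsf{P}}

\title{Local Fredholm boundary conditions beyond the Atiyah--Bott obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

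\begin{document}
\maketitle

\begin{center}{\bf Abstract}\end{center}

\noindent An elliptic differential operator $D$ on a compact manifold with boundary $X$ has an Atiyah--Bott class $o(D)\in K_1(\partial X)$, which must vanish if $D$ is to have a local elliptic boundary condition. It does not vanish for the signature operator, and this is why Atiyah, Patodi and Singer introduced non-local conditions.

\noindent We prove that this class does not obstruct local \emph{Fredholm} boundary conditions. Let $X$ have even dimension $n\geq4$, and let $D$ have order $\mu$ and rank $N$ with $\mu N\geq\max(2n-2,2^{n/2})$. Then:\\
1) There is a differential boundary operator $B$ with smooth coefficients such that $(D,B)$ is Fredholm on smooth sections, has any prescribed index, and satisfies the elliptic estimates with a loss of one derivative.\\
2) If $\mu=1$, the $L^2$ realization of $D$ defined by $Bu=0$ is Fredholm. This applies to the signature operator of every compact oriented $4k$-manifold with boundary.\\
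3) When $o(D)\neq0$ no smaller loss is possible. In dimension two, $o(D)$ obstructs every Fredholm differential condition.

\noindent The proof concentrates the obstruction on an immersed submanifold of $S^*\partial X$ which fibres over the circle with closed Legendrian fibres, and then inverts a Dirac operator along those fibres.

\tableofcontents

\section{Introduction}

Which elliptic operators can be given Fredholm boundary conditions? Carrillo Rouse and Lescure \cite{CL} study this question on manifolds with corners, where a boundary condition means a regularizing perturbation in the $b$-calculus. They describe the obstruction by cycles made of faces. For a smooth boundary their obstruction group is zero. The reason is that their conditions, like those of Atiyah, Patodi and Singer \cite{APS}, may be non-local along a whole face.

The original form of the question asks for \emph{local} conditions, that is, for differential equations on the boundary. Here an obstruction is already present in codimension one. Atiyah and Bott \cite{AB} found a class $o(D)\in K_1(\partial X)$ which vanishes whenever $D$ has a local elliptic boundary condition. In even dimensions it has infinite order for the signature operator and for twisted Dirac operators. These operators are therefore commonly said to have no well-posed local boundary problem; see for instance \cite{SS2}.

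What that statement excludes is the Fredholm property with full elliptic regularity. We show that the obstruction disappears if one derivative is given up.

{\bf The local Fredholm property:} Let $X$ be a compact smooth manifold of dimension $n$ with boundary $Y\neq\emptyset$. Let $D:C^\infty(X;E)\to C^\infty(X;E')$ be an elliptic differential operator of order $\mu\geq1$ between complex bundles of rank $N$. Fix a collar with coordinate $x\geq0$ and put $D_x=-i\partial_x$. A \emph{differential boundary operator} of order $\beta$ is a map
\begin{equation}\label{B}
Bu=\sum_{j<\mu}B_j\,(D_x^ju)|_Y ,
\end{equation}
where $B_j$ is a differential operator on $Y$ of order at most $\beta-j$, with smooth coefficients, from $E|_Y$ to a vector bundle $F$.

\begin{definition}
Let $\delta\geq0$. The operator $D$ has the local Fredholm property $\LF_\delta$ if there is a differential boundary operator $B$ such that
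\[
(D,B):C^\infty(X;E)\longrightarrow C^\infty(X;E')\oplus C^\infty(Y;F)
\]
has finite dimensional kernel and cokernel and, for all $s\geq\mu$ and all smooth $u$,
\begin{equation}\label{est}
\|u\|_{s-\delta}\leq C_s\big(\|Du\|_{s-\mu}+\|Bu\|_{s-\beta-1/2}+\|u\|_0\big).
\end{equation}
\end{definition}

Elliptic (Shapiro--Lopatinskii) conditions give $\LF_0$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ and $D$ be as above, with $n\geq3$.
\begin{enumerate}
\item If $n$ is even and $\mu N\geq\max(2n-2,\,2^{n/2})$, then $D$ has $\LF_1$.
\item If $n$ is odd, $Y$ is orientable and $\mu N\geq2n-2$, then $D$ has $\LF_0$.
\end{enumerate}
In both cases $B$ can be chosen so that $(D,B)$ has any prescribed index.
\end{theorem}

The substance is in the first statement, which assumes nothing about the topology of $X$ or about $o(D)$. In the second, $o(D)$ turns out to vanish automatically.

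\begin{corollary}\label{cor}
Let $X$ be a compact Riemannian manifold with boundary, of even dimension $n\geq4$.
\begin{enumerate}
\item Let $D$ be the signature operator ($X$ oriented), or a spin$^c$ Dirac operator twisted by a bundle of rank at least $2$ (at least $3$ if $n=4,6$). Then $D$ has $\LF_1$, for an operator $B$ such that
\[
D:\{u\in L^2:\ Du\in L^2,\ Bu=0\}\longrightarrow L^2
\]
is Fredholm.
\item For every elliptic differential operator $D$ of order $\mu$, the operator $D\oplus(d+d^*)^\mu$ has $\LF_1$. Here $d+d^*$ acts on forms of all degrees.
\end{enumerate}
\end{corollary}

The summand in the second statement does not change $o(D)$. Both the loss and the dimension in Theorem \ref{main} are optimal:

\begin{theorem}\label{sharp}
If $D$ has $\LF_\delta$ for some $\delta<1$, then $o(D)=0$. If $n=2$ and $(D,B)$ is Fredholm on smooth sections for some differential boundary operator $B$, then $o(D)=0$.
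\end{theorem}

{\bf Fibred cycles:} The mechanism is visible when $Y=S^1\times Z$ and the Dirac operator $L:C^\infty(S^+)\to C^\infty(S^-)$ of $Z$ is invertible. The Dirac operator of $Y$ splits into blocks $\left(\begin{smallmatrix}k&\lambda\\ \lambda&-k\end{smallmatrix}\right)$, with $k\in\ZZ$ and $\lambda$ a singular value of $L$. The second component of the positive unit eigenvector is at least $\lambda/(2\sqrt{k^2+\lambda^2})$. So the pointwise projection onto $S^-$ is bijective on the smooth positive spectral subspace, with an inverse of order one. It fails to be elliptic exactly at the covectors $dt$, where $t$ is the circle variable.

A general boundary has no such structure, but we will find one in its cosphere bundle. Open books allow us to represent $o(D)$ by a manifold $M$ fibred over the circle (Section \ref{sec3}). The flexibility of Legendrian immersions places $M$ in $S^*Y$ with the same contact neighbourhood as the section $dt$ of $S^*M$ (Section \ref{sec4}). Fourier integral operators then transplant the fibrewise inverse. Finally, since $M$ is finite over $Y$, the resulting condition can be made differential (Section \ref{sec5}).

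Three cases are not settled here: operators below the rank bound, non-orientable boundaries when $n$ is odd, and boundaries with corners. For even $n$ the rank of a first order elliptic operator is a multiple of $2^{n/2-1}$ \cite{ALP}. Thus for even $n\geq8$ the only first order operators left out are those of minimal rank, such as the untwisted Dirac operator.

The obstruction of \cite{CL} was computed further in \cite{CLV,SV,CL2}. The class $o(D)$ was placed in $K$-homology by Baum, Douglas and Taylor \cite{BDT}; see \cite{EL} for a recent extension. The first half of Theorem \ref{sharp} is a version of their argument, included to show optimality. The general constructions we know for operators with $o(D)\neq0$ use non-local projections: spectral ones \cite{APS}, arbitrary pseudodifferential ones \cite{Sz}, or Szeg\H{o} projections in Epstein's subelliptic problems \cite{Ep}. Conditions like the one in the product example appear in \cite{Sch}. The study of non-elliptic problems through the Calder\'on projector goes back to H\"ormander \cite{H66}, and the analysis along the leaves of an involutive characteristic set to \cite{DH}. Polynomial approximation of symbols comes from \cite{AB}, and the role of parity is developed by Savin and Sternin \cite{SS1}. Our contact topological input is the existence of positive Legendrian loops, due to Laudenbach \cite{Lau} and Liu \cite{Liu}. The device of running through such a loop quickly is that of Eliashberg and Polterovich \cite{EP}.

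\section{Boundary value problems via the Calder\'on projector}

\subsection{Preliminaries on operators, bundles and $K$-homology}

{\bf Operators:} Pseudodifferential and Fourier integral operators are classical, and we use their calculus as in \cite[Chapters 18 and 25]{H}. Conic sets are identified with subsets of the cosphere bundle, whose projection is denoted by $\pi$. We write $\WF(A)$ for the microsupport of $A$, and $\Lambda$ for an invertible operator of order one with symbol $|\xi|$.

On closed manifolds, $\Op^a$ denotes the operators which are bounded $H^s\to H^{s-a}$ for every real $s$. We write $A\equiv A'$ when $A-A'$ is smoothing.

\begin{lemma}\label{neumann}
If $T\in\Op^0$ has essential norm less than one on each $H^s$, then $1+T$ is invertible in $\Op^0$ modulo smoothing operators, and has index zero on $C^\infty$.
\end{lemma}
\begin{proof}
The operator $1+T$ is Fredholm of index zero on each $H^s$. The dimension of its kernel is non-increasing in $s$ and that of its cokernel is non-decreasing, so both are constant. Hence the kernel and the annihilator of the range are smooth. A finite rank smoothing perturbation is then invertible on every $H^s$.
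\end{proof}

{\bf Bundles:} On a closed manifold of dimension $d$, a $K$-theory class of rank at least $d/2$ is the class of a complex vector bundle, unique up to isomorphism.

{\bf $K$-homology:} For a closed manifold $Z$ let
\[
T_Z:K^0(S^*Z)\longrightarrow K_1(Z)
\]
send the range of the symbol of a pseudodifferential projection $\Pi$ to the class of the Toeplitz extension $f\mapsto\Pi f\Pi$. By \cite{BD,BDT},
\begin{equation}\label{T}
T_Z=\pi_*\circ\mathrm{PD},\qquad \ker T_Z=\pi^*K^0(Z).
\end{equation}
Here $\mathrm{PD}$ is Poincar\'e duality for the spin$^c$ structure given by the cooriented contact structure of $S^*Z$, with a sign convention depending only on the dimension.

\subsection{Reduction to the boundary}

Put $m=n-1$, $\bE=(E|_Y)^\mu$ and $\gamma u=(\Lambda^{-j}D_x^ju|_Y)_{j<\mu}$. We use the following results of Calder\'on and Seeley \cite{Se}.

For $s\geq\mu$, the range of $D:H^s\to H^{s-\mu}$ is defined by finitely many smooth orthogonality conditions, and on it $D$ has a bounded right inverse $R$ independent of $s$. On the null solutions in $H^s$, $s\geq0$, the map $\gamma$ is bounded into $H^{s-1/2}$, with a finite dimensional smooth kernel. Its range is the range of a pseudodifferential projection $C$ of order zero. There is a Poisson operator $\mathcal P:H^{s-1/2}\to H^s$ with $D\mathcal P=0$ and $\gamma\mathcal P=C$.

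The symbol $c(\xi)$ of $C$ projects onto $E_+(\xi)$ along $E_-(\xi)$, where $E_\pm(\xi)$ consists of the Cauchy data of the solutions of $\sigma(D)(\xi,D_x)v=0$ that decay at $\pm\infty$. The substitution $x\mapsto-x$ gives
\begin{equation}\label{parity}
\tau E_+(\xi)=E_-(-\xi),\qquad \tau=\mathrm{diag}((-1)^j)_{j<\mu}.
\end{equation}
For $n\geq3$ the cotangent spheres of $Y$ are connected, so $E_+$ has rank $r=\mu N/2$. The \emph{Atiyah--Bott class} is
\[
o(D)=T_Y[E_+]\in K_1(Y).
\]

To an operator \eqref{B} we attach the pseudodifferential operator of order zero
\[
P_B=(\Lambda^{-\beta}B_j\Lambda^j)_{j<\mu}\circ C .
\]
Thus $P_B\gamma v=\Lambda^{-\beta}Bv$ when $Dv=0$. A \emph{parametrix} of an operator $P=PC$ will mean an operator $G=CG$ with $PG\equiv1$ and $GP\equiv C$.

\begin{lemma}\label{reduction}
The problem $(D,B)$ is Fredholm on smooth sections if and only if $P_B:C\,C^\infty(Y;\bE)\to C^\infty(Y;F)$ is, and the indices differ by a constant depending only on $D$. If $P_B$ has a parametrix $G\in\Op^\delta$, then $B$ gives $\LF_\delta$. If moreover $\mu=\delta=1$, the $L^2$ realization defined by $Bu=0$ is Fredholm.
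\end{lemma}
\begin{proof}
The first assertion holds because $D$ has finite dimensional cokernel and $\gamma:\ker D\to\mathrm{im}\,C$ is onto with finite dimensional kernel.

Suppose $G$ exists. Then $P_B$ is Fredholm. Write $u=RDu+v$, so that $Dv=0$. The right side of \eqref{est} controls $\|RDu\|_s$, $\|P_B\gamma v\|_{s-1/2}$ and $\|v\|_0$. Applying $G$, it controls $\|\gamma v\|_{s-\delta-1/2}$, hence $\|v\|_{s-\delta}$.

Let $\mu=\delta=1$. Elements of the maximal domain have traces in $H^{-1/2}$, so the realization is closed. An element of its kernel has $P_B\gamma u=0$, so it is smooth. Modify $G$ by a smoothing operator so that $P_BG-1$ has finite rank. For $f$ in a subspace of finite codimension of $L^2$, the section
\[
u=Rf-\mathcal PG\Lambda^{-\beta}BRf
\]
satisfies $Du=f$ and $Bu=0$. It lies in $L^2$, because $G$ maps $H^{1/2}$ to $H^{-1/2}$.
\end{proof}

\section{The Atiyah--Bott class in terms of fibred cycles}\label{sec3}

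\subsection{Reduction to Clifford modules}

Clifford multiplication is taken self-adjoint, with $\cl(\xi)^2=|\xi|^2$. For an ungraded Clifford module $S$, let $S_+$ be the bundle $\ker(\cl(\xi)-1)$ on the cosphere bundle. Its image under $T$ is the $K$-homology class of the Dirac operator of $S$.

\begin{proposition}\label{clifford}
There is a Clifford module $S$ over $Y$ with $o(D)=T_Y[S_+]$. If $n\geq3$ is odd and $Y$ is orientable, then $o(D)=0$.
\end{proposition}
\begin{proof}
The class $o(D)$ depends only on the class of $\sigma(D)$ in $K^0(T^*X|_Y)$ \cite{AB,BDT}. Since $\sigma(D)(-\zeta)=(-1)^\mu\sigma(D)(\zeta)$, this class comes from $K^0_{\ZZ/2}(T^*X|_Y)$, for the antipodal action. By Karoubi's Thom isomorphism \cite{K}, for any Euclidean bundle $V$ over a compact space, $K^0_{\ZZ/2}(V)$ is generated by the Clifford symbols of graded $\mathrm{Cl}(V)$-modules. Reversing a grading changes the sign of the non-equivariant class. So we may replace $\sigma(D)|_Y$ by the symbol of one graded module. For that symbol $E_+=S_+$, where $S$ is the even part with its induced action of $T^*Y$.

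If $Y$ is oriented and even dimensional, the chirality operator of $S$ anticommutes with $\cl(\xi)$. Projection onto one of its eigenbundles then identifies $S_+$ with a bundle pulled back from $Y$.
\end{proof}

\subsection{Fibred cycles}

\begin{definition}
Let $m=\dim Y\geq3$ be odd. A fibred cycle $(M,t,f)$ over $Y$ consists of a closed spin$^c$ manifold $M$ of dimension $m$, a submersion $t:M\to\RR/\ZZ$ and a map $f:M\to Y$, such that:
\begin{itemize}
\item $f^*TY$ is stably isomorphic to $TM$;
\item in each component of $M$, the fibres of $t$ are connected and their Dirac operators have index zero.
\end{itemize}
\end{definition}

\begin{proposition}\label{cycle}
If $n\geq4$ is even, there is a fibred cycle with $f_*[M]=o(D)$.
\end{proposition}
\begin{proof}
{\bf Step 1: a spin$^c$ cycle with the right tangent bundle.} This is the projective bundle transfer, as in \cite{Seg}. Take $S$ from Proposition \ref{clifford}. On the orientation cover $\tilde Y$ the complex volume element is a central involution, and the deck transformation exchanges its eigenbundles. So $o(D)$ is the image of the Dirac class of the positive eigenbundle $S'$.

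Locally $S'=\mathbb S\otimes V$, with $\mathbb S$ the spinor bundle. Let $\PP\to\tilde Y$ be the bundle of irreducible quotient modules of $S'$. Its fibres are complex projective spaces. The tautological quotient, locally $\mathbb S\otimes\mathcal O(1)$, and the complex vertical bundle $T_v\PP$ define a spin$^c$ structure on $\PP$.

Let $Y'$ be the zero set of a transverse section of $T_v\PP$. Its normal bundle is $T_v\PP$. Hence $Y'$ is a spin$^c$ manifold of dimension $m$ and $TY'$ is stably the pull-back of $TY$. Its class in $K_1(\PP)$ is $[\PP]\cap\sum_p(-1)^p\bigwedge^pT_v^*\PP$. By the families index theorem, the image of this class in $K_1(\tilde Y)$ is the Dirac class of the virtual module given locally by
\[
\mathbb S\otimes\sum_{p,q}(-1)^{p+q}H^q\big(\PP_y,\Omega^p(1)\big).
\]
By Bott's formula only $H^0(\mathcal O(1))=V$ is nonzero, so this module is $S'$. Thus $[Y']$ maps to $o(D)$.

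{\bf Step 2: a surgery.} We treat each component of $Y'$ separately. Every closed connected oriented manifold of odd dimension at least three has an open book decomposition with nonempty binding \cite{Al,Law,Q}. Let $\pg$ be the page, which is connected, and let $\partial\pg\times D^2$ be a neighbourhood of the binding. Put
\[
W=(Y'\times[0,1])\cup_{\partial\pg\times D^2\times\{1\}}(\pg\times D^2).
\]
This is a bordism from $Y'$ to
\[
M=\big(Y'\setminus(\partial\pg\times\mathrm{int}\,D^2)\big)\cup(\pg\times S^1),
\]
which fibres over the circle with connected fibre $\pg\cup_\partial\pg$.

The manifold $W$ deformation retracts onto $Y'\cup_{\partial\pg}\pg$. Mapping $\pg$ onto one closed page gives a retraction $\rho:W\to Y'$. The bundles $TW$ and $\rho^*TY'\oplus\RR$ agree on $Y'$. On $\pg$ both are $T\pg\oplus\RR^2$, because the page is cooriented. Along $\partial\pg$ the two identifications differ by the identity of $T\partial\pg$ plus a constant $3\times3$ matrix. We make its determinant positive by reversing, if necessary, a trivial summand over $\pg$. Then the identifications glue, and $TW\cong\rho^*TY'\oplus\RR$.

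Pull the spin$^c$ structure back to $W$. Then $\rho_*[M]=[Y']$, and $TM$ is stably $\rho^*TY'$. The index on a fibre of $M$ is the integral of a class pulled back by $\rho$. It vanishes because, up to homotopy, $\rho$ maps that fibre into a page, and $H^{m-1}(\pg;\mathbb Q)=0$.
\end{proof}

\section{Fibred cycles in the cosphere bundle}\label{sec4}

In this section $n\geq4$ is even and $(M,t,f)$ is given by Proposition \ref{cycle}. Let $\alpha$ be the canonical contact form of $S^*Y$. We identify $M$ with the section $\Sigma_0\subset S^*M$ defined by $dt$.

\subsection{Pre-Lagrangian immersions}

We need two results on Legendrian immersions of a closed connected manifold $Z$.

\begin{itemize}
\item[(H)] The Legendrian immersions of $Z$ into a contact manifold are weakly homotopy equivalent to the formal ones. A formal one is a map covered by a monomorphism of $TZ$ onto a Lagrangian subbundle of the contact distribution. This is Gromov's $h$-principle \cite[Chapter 16]{EM}.
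\item[(P)] Let $\dim Z\geq2$, and give $J^1Z$ the form $\alpha_0=du-p\,dq$. There is a contractible loop $(A_\theta)_{\theta\in\RR/\ZZ}$ of Legendrian immersions $Z\to J^1Z$ with $\alpha_0(\partial_\theta A_\theta)>0$, and a Legendrian regular homotopy from the zero section to $A_0$.
\end{itemize}
To obtain (P), note that the zero section is Legendrian regularly homotopic to a loose Legendrian embedding (\cite{Mu}, \cite[Chapter 7]{CE}). By Liu's theorem \cite{Liu}, every loose Legendrian in a contact manifold of dimension at least five is the base point of a contractible positive loop of Legendrian embeddings.

A smooth map $g:M\to Y$ has \emph{finite multiplicity} if at every $x$ the algebra of germs $C^\infty_x(M)/(g^*\mathfrak m_{g(x)})$ is finite dimensional, where $\mathfrak m_y$ is the maximal ideal at $y$.

\begin{proposition}\label{immersion}
After a small isotopy of $t$, there is an immersion $\iota:M\to S^*Y$ such that:
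\begin{enumerate}
\item $\pi\iota$ is homotopic to $f$, and $\iota^*\alpha$ is a positive multiple of $dt$;
\item $\iota$ has no triple points, and its double points form curves;
\item $\pi\iota$ has finite multiplicity;
\item $\iota$ extends to a local contactomorphism $\chi:\Omega\to S^*Y$, preserving coorientations, on a tubular neighbourhood $\Omega$ of $\Sigma_0$ in $S^*M$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1: Legendrian fibres.} As $m$ is odd, $S^*Y$ has a section $v$. Along it the contact distribution is $v^\perp\otimes\CC$. Let $T_vM=\ker dt$. The bundles $T_vM\otimes\CC$ and $f^*v^\perp\otimes\CC$ are stably isomorphic of rank $m-1\geq m/2$, hence isomorphic. So $v\circ f$ is a family of formal Legendrian immersions of the fibres of $t$. By (H) it is homotopic to a smooth map $\iota_0$ which is a Legendrian immersion on each fibre.

{\bf Step 2: positivity.} Write a component of $M$ as $Z\times[0,1]$ with its ends identified. Compose $\iota_0$ with the Reeb flow at time $a(t)$, where $a$ is periodic and $a'$ is large on $I=[0,\frac14]\cup[\frac34,1]$. Then $\alpha(\partial_t\iota_0)>0$ over $I$.

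Extend $\iota_0(\cdot,t)$, for $0\leq t\leq1$, to a smooth family $\Phi_t$ of cooriented contact immersions of a neighbourhood of the zero section of $J^1Z$. Define a smooth path $N_t$ of Legendrian immersions in $J^1Z$ as follows. Near $t=0$ and $t=1$ it is the zero section. On $[0,\frac18]$ it follows the regular homotopy of (P), and on $[\frac78,1]$ it follows it backwards. On $[\frac18,\frac78]$ it is $A_{k\theta(t)}$. Here $k$ is a positive integer, and $\theta$ is non-decreasing from $0$ to $1$, constant near the ends, with $\theta'>0$ on $[\frac14,\frac34]$.

With $d_\varepsilon(q,p,u)=(q,\varepsilon p,\varepsilon u)$, set $\iota(\cdot,t)=\Phi_t\circ d_\varepsilon\circ N_t$. Then
\[
\alpha(\partial_t\iota)=\alpha(\partial_t\Phi_t)\circ d_\varepsilon\circ N_t+\varepsilon\,h\,\alpha_0(\partial_tN_t),
\]
where $h$ lies between two positive constants. The images of the $N_t$ lie in a compact set independent of $k$. For small $\varepsilon$ and $t\in I$, the first term has a positive lower bound, and the second is either non-negative or $O(\varepsilon)$ uniformly in $k$. Fix $\varepsilon$ so that the sum is positive over $I$. Then choose $k$ so large that it is positive over $[\frac14,\frac34]$.

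The map $\iota$ equals $\iota_0$ near $t=0,1$. It is homotopic to $\iota_0$ since the loop $A$ is contractible. Its fibres are immersed Legendrians and $\alpha(\partial_t\iota)>0$, so it is an immersion satisfying 1.

{\bf Step 3: general position.} Rescale $\iota$ to a map $\lambda:M\to T^*Y\setminus0$ which pulls the Liouville form back to $dt$. This is a Lagrangian immersion. Perturb it, in an immersed Weinstein neighbourhood, to the graph of a small exact form. The Liouville form then pulls back to $d(t+g)$ with $g$ small, and $t+g$ is a fibration isotopic to $t$. So 1 is preserved.

These perturbations move distinct points independently in all normal directions. Generically, therefore, the double points of $\iota$ have dimension $2m-(2m-1)=1$ and the triple points have dimension $3m-2(2m-1)<0$. This gives 2.

Locally $\lambda$ has a generating function $\varphi(y',\xi'')$, and $\pi\lambda=(y',-\partial\varphi/\partial\xi'')$. The multiplicity at a point is the Milnor number of $\varphi(y',\cdot)$ minus its affine part. Function germs of infinite Milnor number have infinite codimension \cite{T}; in particular, for large $l$ their $l$-jets lie in an algebraic set of codimension greater than $m$. Compactly supported changes of $\varphi$ are exact perturbations. Thom's transversality theorem now gives 3 generically.

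{\bf Step 4: the neighbourhood.} Choose a Lagrangian complement of $d\iota(T_vM)$ in the contact distribution. With $\alpha$ normalized along $\iota$ to pull back to $dt$, the form $d\alpha$ identifies this complement with $T_v^*M$. Do the same for $\Sigma_0\subset S^*M$. The two tubular maps give two contact forms near the zero section of $T_v^*M$. At points of $M$ these forms agree, and their differentials agree on the common kernel. Their convex combinations are therefore contact near $M$. Gray's isotopy fixes $M$ and yields $\chi$.
\end{proof}

We put $\Sigma=\iota(M)$.

\subsection{A symbol which degenerates only on $\Sigma$}

Choose a metric on $M$ with $|dt|=1$. From now on $S$ is the spinor bundle of $M$. It splits into the eigenbundles $S^\pm$ of $\cl(dt)$, each of rank $\nu=2^{n/2-2}$. For $\xi\in S^*M$, let
\[
\ell(\xi):S^+\longrightarrow S^-
\]
be Clifford multiplication by the component of $\xi$ orthogonal to $dt$. We take $\Omega$ inside the hemispheres centred at $dt$. On $\Omega$ the symbol $\ell$ vanishes on $\Sigma_0$ and is invertible elsewhere. It defines a compactly supported class $[\ell]\in K^0(\Omega)$. Let $\chi_!$ be the push-forward by the local diffeomorphism $\chi$.

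\begin{lemma}\label{class}
$T_Y(\chi_![\ell])=o(D)$.
\end{lemma}
\begin{proof}
The projection $S_+(\xi)\to S^-$ is invertible unless $\xi=dt$. On $\Omega$ it becomes $\ell$ under the isomorphism $1+\cl(\xi):S^+\to S_+(\xi)$. So $[\ell]$ extends to $[S_+]-[\pi^*S^-]$ on $S^*M$, and $T_M[\ell]=[M]$. The map $\chi$ preserves the spin$^c$ structures in \eqref{T}, and $\pi\chi$ is homotopic to $f\pi$ on $\Omega$. Hence $T_Y(\chi_![\ell])=f_*T_M[\ell]=f_*[M]$.
\end{proof}

\begin{definition}\label{modelled}
A morphism $p:A\to A'$ of bundles over $S^*Y$ is modelled on $\ell$ if, after shrinking $\Omega$, there are morphisms $j_+:S^+\to\chi^*A$ and $j_-:S^-\to\chi^*A'$ over $\Omega$ with $pj_+=j_-\ell$, which induce isomorphisms
\[
\bigoplus_{\iota(x)=z}S^+_x\cong\ker p(z),\qquad \bigoplus_{\iota(x)=z}S^-_x\cong\mathrm{coker}\,p(z)\qquad(z\in S^*Y).
\]
\end{definition}

Such a morphism is invertible off $\Sigma$. Near a point of $\Sigma$ it is block triangular, with one block $\ell$ for each branch and one invertible block. Consequently
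\begin{equation}\label{loj}
|p(z)^{-1}|\leq \mathrm{const}\cdot\dist(z,\Sigma)^{-1}.
\end{equation}

\begin{proposition}\label{symbol}
If $r\geq\max(m,2\nu)$, there are a bundle $F$ of rank $r$ over $Y$ and a morphism $p:E_+\to\pi^*F$ modelled on $\ell$.
\end{proposition}
\begin{proof}
{\bf Step 1: large rank.} Shrink $\Omega$, and cover its closure by finitely many open sets on which $\chi$ is injective and $S^-$ is trivial. A quadratic partition of unity gives an isometric embedding $\kappa:S^-\to\CC^K$ over $\Omega$, with orthogonal ranges at distinct points of a fibre of $\chi$.

Consider the sheaf of smooth $\CC^K$-valued functions $s$ on $S^*Y$ such that $\kappa^*(s\circ\chi)=\ell w$ for a smooth section $w$ of $S^+$. Near $z$, only the sheets through $\iota^{-1}(z)$ impose a condition. There $s$ is freely determined by $w$ on these sheets and by its component orthogonal to the corresponding ranges of $\kappa$. So the sheaf is that of a vector bundle $A$. Its inclusion $p:A\to A'=\CC^K$ is modelled on $\ell$, with $j_-=\kappa$ and $j_+w=\kappa\ell w$.

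The class $\chi_![\ell]$ is the index of $\ell$ on the Hilbert $C(S^*Y)$-modules with fibres $\bigoplus_{\chi(x)=z}S^\pm_x$. Multiplied by a cutoff equal to one near $\Sigma_0$, the pair $(j_+,j_-)$ maps this Fredholm complex to $p$, and it is a quasi-isomorphism on each fibre. Hence $[A]-[A']=\chi_![\ell]$.

By Lemma \ref{class} and \eqref{T}, $[E_+]-\chi_![\ell]=\pi^*[F]$ for a class $[F]$ of rank $r$. As $r\geq m$, it is the class of a bundle. After adding to $p$ the identity of a suitable bundle, we have $[A]=[E_+]+k$ and $[A']=[\pi^*F]+k$ for some $k\geq0$.

{\bf Step 2: lowering the rank.} Suppose that $A$ has rank $a\geq r+1$. The kernel of $p$ has dimension $0$ off $\Sigma$, $\nu$ at simple points of $\Sigma$ and $2\nu$ at double points. Our hypothesis gives
\[
2a>2m-1,\qquad 2(a-\nu)>m,\qquad 2(a-2\nu)>1 .
\]
So a generic section $s$ of $A$ avoids $\ker p$ everywhere. The induced morphism $A/\CC s\to A'/\CC ps$ has the same kernels and cokernels, and is again modelled on $\ell$. After $k$ steps we have bundles of rank $r$ with classes $[E_+]$ and $[\pi^*F]$. Since $2r\geq\dim S^*Y$, they are isomorphic to $E_+$ and $\pi^*F$.
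\end{proof}

\section{The construction of the boundary operator}\label{sec5}

We keep the notation of Section \ref{sec4} and fix $p$ as in Proposition \ref{symbol}.

\subsection{The model operator}

The Keller--Maslov bundle of the graph of $\chi$ is the pull-back to $\Omega$ of a flat line bundle $\mathcal M$ on $M$. Let $L_0$ be the fibrewise Dirac operator from $S^+\otimes\mathcal M$ to $S^-\otimes\mathcal M$. Since $\mathcal M$ is flat, $L_0$ has index zero on each fibre of each component.

\begin{lemma}\label{invertible}
There is a bundle map $V$ such that $L=L_0+V$ is invertible on every fibre.
\end{lemma}
\begin{proof}
We may assume that $M$ is connected. Fix a fibre, and suppose that $L_0+V$ has there a nonzero kernel element $u$. Its adjoint then has a nonzero kernel element $w$. By unique continuation each is nonzero on a dense open set, so $\langle V'u,w\rangle\neq0$ for some bundle map $V'$. Adding a small multiple of $V'$ lowers the dimension of the kernel. After finitely many steps the operator is invertible on this fibre.

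By compactness there is a finite dimensional complex space $\mathcal V$ of bundle maps which contains a successful choice for each $t$. The pairs $(t,V)$ where invertibility fails are locally the zeros of a determinant $\Delta(t,V)$. It is smooth in $t$, holomorphic in $V$, and not identically zero for any $t$. Each zero lies in one of the sets
\[
\{\partial_V^a\Delta=0,\ d_V\partial_V^a\Delta\neq0\},
\]
with $a$ a multi-index. These are submanifolds of real codimension two in $\RR/\ZZ\times\mathcal V$, so their projections to $\mathcal V$ have measure zero.
\end{proof}

The inverse $L^{-1}$ is a smooth family of pseudodifferential operators of order $-1$ on the fibres. A smooth family of order zero belongs to $\Op^0$ on $M$: this is clear on $H^k$ for integers $k\geq0$, and follows in general by duality and interpolation. The operator $\bL=\Lambda^{-1}L$ has order zero and symbol $\ell$, and therefore
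\begin{equation}\label{model}
\bL^{-1}\in\Op^1,\qquad \nabla_w\bL^{-1}\in\Op^1\quad\mbox{for every vertical vector field }w.
\end{equation}

\subsection{A pseudodifferential boundary condition}

\begin{theorem}\label{psido}
There is a pseudodifferential operator $P=PC$ of order zero, with symbol $pc$, which has a parametrix $G\in\Op^1$. Moreover, for a pseudodifferential operator $A$ of order zero with symbol $a$:
\begin{enumerate}
\item if $a$ vanishes on $\Sigma$, then $AG\in\Op^0$;
\item if $\WF(A)\cap\Sigma=\emptyset$, then $AG$ is pseudodifferential with symbol $ap^{-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Multiply $j_\pm$ by a common cutoff, supported in $\Omega$ and equal to one near $\Sigma_0$. By the choice of $\mathcal M$, they are the symbols of Fourier integral operators of order zero
\[
J_+=CJ_+:C^\infty(M;S^+\otimes\mathcal M)\to C^\infty(Y;\bE),\qquad J_-:C^\infty(M;S^-\otimes\mathcal M)\to C^\infty(Y;F),
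\]
associated with the graph of $\chi$. If $J$ is associated with this graph and $K$ with the inverse relation, then $JK$ is pseudodifferential on $Y$. Its symbol is a sum over the fibres of $\chi$. Below, $\Xi$ and $\Theta$ denote pseudodifferential operators of order zero on $M$.

{\bf Step 1: left inverses of $J_\pm$.} Let $z\in\Sigma$ and $\iota^{-1}(z)=\{x_i\}$. A small neighbourhood $O$ of $z$ is the diffeomorphic image of disjoint neighbourhoods $O_i\subset\Omega$ of the $x_i$, with $\iota^{-1}(O)\subset\bigcup O_i$. Let $U_i$ be an elliptic Fourier integral operator of order zero for $\chi|_{O_i}$, with values in a trivial bundle, and let $U_i'$ be a microlocal inverse. The row $\bJ_\pm=(J_\pm U_i')_i$ is pseudodifferential. By Definition \ref{modelled} its symbol is injective on $O$, if $O$ is small. Let the column $(K_i)_i$ be a microlocal left inverse on $O$. Then
\[
\Theta U_i'K_iJ_\pm\Xi\equiv\Theta\Xi
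\]
whenever $\WF(\Theta)\subset O_i$ and $\WF(\Xi)\cap\chi^{-1}\chi(\WF(\Theta))\subset\bigcup_lO_l$. For given $\Theta$, the last condition holds as soon as $\WF(\Xi)$ is close enough to $\Sigma_0$.

Sum over a finite microlocal partition of unity $(\Theta)$ near $\Sigma_0$. We obtain Fourier integral operators $K_+=K_+C$ and $K_-$ of order zero, and a neighbourhood $\Omega_1$ of $\Sigma_0$, such that
\begin{equation}\label{KJ}
K_\pm J_\pm\Xi\equiv\Xi\qquad\mbox{if }\WF(\Xi)\subset\Omega_1 .
\end{equation}

{\bf Step 2: the operator $P$.} Let $P_1=P_1C$ have symbol $pc$. Since $pj_+=j_-\ell$, the operator $J_-\bL-P_1J_+$ has order $-1$. Put
\[
P=P_1+(J_-\bL-P_1J_+)K_+ .
\]
This is pseudodifferential with symbol $pc$, and by \eqref{KJ}
\begin{equation}\label{inter}
PJ_+\Xi\equiv J_-\bL\,\Xi\qquad\mbox{if }\WF(\Xi)\subset\Omega_1 .
\end{equation}
From now on $\Xi$ and $\Xi_1$ are microsupported in $\Omega_1$, with $\Xi$ microlocally the identity near $\Sigma_0$ and $\Xi_1$ microlocally the identity near $\WF(\Xi)$. We use the same letters on both half-spinor bundles.

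{\bf Step 3: a right parametrix.} The operator $PP^*+J_-\Xi\Xi^*J_-^*$ is pseudodifferential. It is elliptic, because the ranges of $j_-$ span the cokernel of $p$. Let $H$ be a parametrix, and put
\begin{equation}\label{G}
G=CP^*H+J_+\Xi_1\bL^{-1}\Xi\Xi^*J_-^*H\in\Op^1 .
\end{equation}
The operator $J_-\bL(1-\Xi_1)$ is microsupported, on the side of $M$, in $\Omega\setminus\WF(\Xi)$, where $\bL$ is elliptic. Modulo smoothing operators it therefore equals $J'\bL$, with $J'\Xi\equiv0$. By \eqref{inter},
\[
PJ_+\Xi_1\bL^{-1}\Xi\equiv J_-\Xi-J_-\bL(1-\Xi_1)\bL^{-1}\Xi\equiv J_-\Xi .
\]
Hence $PG\equiv1$.

{\bf Step 4: a left parametrix.} Consider the pseudodifferential operator $R_0=C-J_+\Xi K_+$. We claim that $R_0\equiv QP$ for a pseudodifferential $Q$ of order zero. By a partition of unity it suffices to prove this microlocally. It is clear off $\Sigma$.

Near $z\in\Sigma$ we have $R_0\bJ_+\equiv0$ by \eqref{KJ}, and $P\bJ_+$ factors through $\bJ_-$ by \eqref{inter}. Choose $T=CT$ such that the symbol of $(\bJ_+,T)$ is an isomorphism onto $E_+$. Complete $\bJ_-$ to an elliptic operator, and let $T'$ consist of the complementary rows of its parametrix, so that $T'\bJ_-\equiv0$. By Definition \ref{modelled}, $T'PT$ is elliptic at $z$. Then
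\[
R_0\equiv R_0T(T'PT)^{-1}T'P\qquad\mbox{near }z,
\]
since the two sides agree after composition with $\bJ_+$, with $T$ and with $1-C$. This proves the claim.

Apply $K_-P$ to $C\equiv QP+J_+\Xi K_+$. By \eqref{inter} and \eqref{KJ}, we get $K_-(1-PQ)P\equiv\bL\,\Xi K_+$. Therefore
\[
C\equiv\big(Q+J_+\bL^{-1}K_-(1-PQ)\big)P .
\]
So $P$ has a left parametrix in $\Op^1$, and consequently $GP\equiv C$.

{\bf Step 5: the two properties.} If $a$ vanishes on $\Sigma$, the symbol of $AJ_+\Xi_1$ vanishes on $\Sigma_0$. In $\Omega$ the ideal of $\Sigma_0$ is generated by the symbols of finitely many vertical vector fields $w_i$. Hence $AJ_+\Xi_1=\sum F_i\nabla_{w_i}+F_0$, with Fourier integral operators $F_i$ and $F_0$ of order $-1$. Property 1 follows from \eqref{model} and \eqref{G}. If $\WF(A)$ misses $\Sigma$, then $AC\equiv A'P$ for some $A'$ with symbol $ap^{-1}$, and $AG\equiv A'$.
\end{proof}

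\subsection{The final step: a differential boundary condition}

Since $P$ is not elliptic, a uniform approximation of its symbol is not enough. We also need interpolation along $\Sigma$. Let $\mathcal I$ be the ideal of smooth functions on $S^*Y$ which vanish on $\Sigma$. The following lemma is proved in the appendix.

\begin{lemma}\label{interp}
Let $a$ be a smooth even (resp. odd) section over $S^*Y$ of a bundle pulled back from $Y$, and let $\varepsilon>0$. For every sufficiently large even (resp. odd) $k$ there is a smooth section $b$, fibrewise a homogeneous polynomial of degree $k$, such that $b-a$ has coefficients in $\mathcal I^2$ and $|b-a|\leq\varepsilon\,\dist(\cdot,\Sigma)$.
\end{lemma}

\begin{theorem}\label{differential}
Suppose that $P$ and $G$ have the properties in Theorem \ref{psido} and that \eqref{loj} holds. Then there is a differential boundary operator $B$ such that $P_B$ has a parametrix in $\Op^1$ and has the same index as $P$.
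\end{theorem}
\begin{proof}
For a symbol $q=qc:\pi^*\bE\to\pi^*F$, put
\[
q^\pm(\xi)=q(\xi)\pm q(-\xi)\tau .
\]
By \eqref{parity}, $q^\pm c=q$. Also $q^\pm(-\xi)=\pm q^\pm(\xi)\tau$, so the $j$th column of $q^\pm$ has parity $\pm(-1)^j$.

Apply Lemma \ref{interp} to the columns of $(pc)^+$, with degrees $\beta-j$ for a large even $\beta$. We obtain a differential boundary operator $B'$ of order $\beta$ such that the symbol $e$ of $P_{B'}-P$ has coefficients in $\mathcal I^2$. By \eqref{loj} we can arrange that
\begin{equation}\label{small}
|ep^{-1}|\leq\tfrac12\qquad\mbox{off }\Sigma .
\end{equation}
Thus $P_{B'}-P=\sum A_iA_i'+A_{-1}$. Here $A_i$ and $A_i'=A_i'C$ have order zero and symbols vanishing on $\Sigma$, and $A_{-1}=A_{-1}C$ has order $-1$, with symbol $q$.

Apply the lemma again, to the columns of $-q^-$, with degrees $\beta+2l-1-j$ for a large $l$. Let $B''$ be a differential boundary operator of order $\beta+2l-1$ with these symbols. We may take $\Lambda^2=1+\nabla^*\nabla$ on $F$, so that
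\[
B=\Lambda^{2l}B'+B''
\]
is differential, of order $\beta+2l$. The operator $P_B-P_{B'}$ has order $-1$, and its symbol equals $-q$ on $\Sigma$. Its sum with $A_{-1}$ is therefore $\Lambda^{-1}$ times an operator of order zero whose symbol vanishes on $\Sigma$. We conclude that
\[
\mathcal E:=P_B-P=\sum A_iA_i',
\]
a finite sum in which every factor has order at most zero and an order zero symbol vanishing on $\Sigma$. The symbol of $\mathcal E$ is still $e$.

By property 1 of Theorem \ref{psido}, $A_i'G\in\Op^0$, so $\mathcal EG\in\Op^0$. Let $\Psi_\eta$ have a scalar symbol with values in $[0,1]$, be microlocally the identity near $\Sigma$, and be microsupported within distance $\eta$ of $\Sigma$. Then
\[
\mathcal EG=\sum(\Psi_\eta A_i)(A_i'G)+(1-\Psi_\eta)\mathcal EG .
\]
Fix $s$ and use the norm $\|\Lambda^s\cdot\|_0$ on $H^s$. The sum has essential norm $O(\eta)$. By property 2 and \eqref{small}, the last term has essential norm at most $\frac12$. Letting $\eta\to0$ shows that $\mathcal EG$ has essential norm at most $\frac12$ on every $H^s$. Since $\mathcal E=\mathcal EC$, we have $P_B\equiv(1+\mathcal EG)P$, and Lemma \ref{neumann} completes the proof.
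\end{proof}

\section{The local Fredholm property and its limits}

\begin{proof}[of Theorem \ref{main}]
Let $n$ be even. The hypothesis on $\mu N=2r$ says exactly that $r\geq\max(m,2\nu)$. So Theorem \ref{psido} provides $P$ and $G$.

Since $F$ has rank at least $m$, multiples of the Bott generator of $\pi_{2m-1}(GL_m(\CC))$, placed over a ball of $Y$, give elliptic operators $V$ of order zero on $F$ of every index. The operator $VP$, with $G$ composed with a parametrix of $V$, still satisfies the hypotheses of Theorem \ref{differential}. That theorem and Lemma \ref{reduction} give $\LF_1$ with any index.

Let $n$ be odd and $Y$ orientable. By Proposition \ref{clifford} and \eqref{T}, $[E_+]$ is a pull-back. As $r\geq m$, there is an isomorphism $p:E_+\to\pi^*F$. Composing with the symbol of some $V$, we prescribe the index. Approximate the columns of $(pc)^+$ uniformly by polynomials of the same parity. This gives $B$ such that the symbol of $P_B$ is invertible on $E_+$ and close to $p$. Lemma \ref{reduction} applies with $\delta=0$.
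\end{proof}

\begin{proof}[of Corollary \ref{cor}]
The signature operator has $N=2^{n-1}$. A Dirac operator twisted by a bundle of rank $w$ has $N=2^{n/2-1}w$. The operator $D\oplus(d+d^*)^\mu$ has rank at least $2^n$. In each case the bound of Theorem \ref{main} holds. The statement about $L^2$ is the last part of Lemma \ref{reduction}.
\end{proof}

\begin{proof}[of Theorem \ref{sharp}]
{\bf 1. Loss less than one.} Fix a large $s$ and put $\sigma=s-\frac32$. Let $\mathcal D$ be the closure of $P_B$, defined on smooth sections, as an unbounded operator from $CH^\sigma(Y;\bE)$ to $H^{\sigma+1}(Y;F)$. The estimate \eqref{est} for $u=\mathcal Pg$ shows that its domain embeds in $H^{\sigma+1-\delta}$, hence compactly in $H^\sigma$. Its range is therefore closed, and it contains a subspace of finite codimension of $C^\infty$. So $\mathcal D$ is Fredholm with compact generalized inverse.

For $f\in C^\infty(Y)$, the operator $P_B\,CfC-fP_B=[P_B,f]C$ has order $-1$, so it is bounded $H^\sigma\to H^{\sigma+1}$. The same holds with $CfC$ and $f$ replaced by their Hilbert space adjoints, which differ from $C\bar fC$ and $\bar f$ by operators of order $-1$. By \cite{BJ}, the essentially unitary operator $\mathcal D(1+\mathcal D^*\mathcal D)^{-1/2}$ intertwines $CfC$ and $f$ modulo compact operators. Hence the Toeplitz extension of $C$ has trivial class, that is, $o(D)=0$.

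{\bf 2. Dimension two.} Fix a boundary circle and one of the two components of its cosphere bundle, say the positive one. Let $a$ be the rank of $E_+$ there and $b$ the rank of $F$. It suffices to show that $a=b$, since $[E_+]$ is then a pull-back.

Choose $U=CU$ and $U'$ of order zero, microsupported in this component, with $U'U\equiv1_{\CC^a}$ and $UU'\equiv C$ microlocally there. Modulo smoothing operators, $T=P_BU$ is a $b\times a$ matrix of operators on the circle. Its coefficients in the Fourier basis decay rapidly off the diagonal. Let $\mathcal T_k$ be the space of trigonometric polynomials with frequencies in $[k,2k]$.

Suppose $a>b$. For large $k$, counting dimensions gives $u_k\in\mathcal T_k^a$ of $L^2$ norm one such that $Tu_k$ has no frequency in $[k-\sqrt k,2k+\sqrt k]$. Then $P_BUu_k\to0$ in $C^\infty$. As $P_B$ is Fredholm, the open mapping theorem shows that $Uu_k\to0$ modulo the finite dimensional kernel. But $Uu_k$ tends weakly to zero in $L^2$ and has norm bounded below, a contradiction.

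Suppose $a<b$. The same count for $T^*$ gives unit vectors $v_k\in\mathcal T_k^b$ with $\|P_B^*v_k\|_0=O(k^{-\infty})$. By the open mapping theorem, $v_k=P_Bg_k+w_k$, where $w_k$ lies in a fixed finite dimensional space of smooth sections and $\|g_k\|_0+\|w_k\|_0$ grows at most polynomially. Then
\[
1=\langle g_k,P_B^*v_k\rangle+\langle w_k,v_k\rangle=O(k^{-\infty}),
\]
again a contradiction.
\end{proof}

\section{Appendix: polynomial interpolation along $\Sigma$}

\begin{proof}[of Lemma \ref{interp}]
Fix $y_0\in Y$. Near $y_0$, trivialize the bundle and choose orthonormal fibre coordinates $\xi_1,\dots,\xi_m$ on $T^*Y$.

The map $\pi\iota$ has finite multiplicity and $M$ is compact, so $y_0$ has finitely many preimages $x$. By Malgrange's preparation theorem \cite{Mal}, each $C_x^\infty(M)$ is a finitely generated module over $C^\infty_{y_0}(Y)$. So the germ of $\xi_i^2\circ\iota$ at $x$ satisfies a monic equation over $C^\infty_{y_0}(Y)$. Multiply these equations over all $x$. We obtain polynomials $g_i(y,\xi_i)$, monic and even in $\xi_i$, which vanish on the part of $\Sigma$ above a neighbourhood $U$ of $y_0$. If there is no preimage, $g_i=1$.

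Extend $a$ to a smooth function on $U\times\RR^m$ of the same parity. Mather's division theorem \cite{Mat} divides a smooth function of $\xi_i\in\RR$ and of parameters by a monic polynomial in $\xi_i$ with smooth coefficients, with smooth quotient and polynomial remainder. Dividing successively by $g_1^2,\dots,g_m^2$ gives
\[
a=a_0+\sum_ih_i\,g_i^2 ,
\]
with $a_0$ polynomial in $\xi$ and $h_i$ smooth. After symmetrization, $a_0$ and the $h_i$ have the parity of $a$. Approximate each $h_i$, uniformly on the cospheres over a compact neighbourhood of $y_0$, by a fibrewise polynomial $h_i'$ of that parity. Then $a_0+\sum h_i'g_i^2$ is a polynomial, and it differs from $a$ by $\sum(h_i'-h_i)g_i^2$.

Sum these polynomials with a partition of unity on $Y$. After multiplication by cutoffs on $Y$, the $g_i$ belong to $\mathcal I$, so they are $O(\dist(\cdot,\Sigma))$. They are fixed before the $h_i'$ are chosen. The error therefore lies in $\mathcal I^2$ and can be made at most $\varepsilon\,\dist(\cdot,\Sigma)$. Finally, multiply the homogeneous components by powers of $|\xi|^2$. This changes nothing on $S^*Y$ and makes the polynomial homogeneous of any large degree of the right parity.
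\end{proof}

\end{document}
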